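\documentclass[twoside,reqno,12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Jumps of the integrated density of states]{Jumps of the integrated density of states of magnetic operators in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

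\begin{abstract}
We prove that the integrated density of states of a Schr\"odinger operator on $\R^2$, with an ergodic magnetic field of mean $b$ and an ergodic electric potential, both with finite fourth moments, has no jump larger than $|b|/2\pi$. For every field some potential attains this bound. Hence the integrated density of states is continuous for all potentials if and only if $b=0$. The same bound holds for Dirac operators with bounded coefficients, while in $\R^3$ a field of constant direction and a bounded potential leave no jumps. Continuity for general bounded potentials was established in \cite{BK} in the absence of a magnetic field. With a field, the earlier results require periodicity or special assumptions on the distribution of the coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Let
\begin{equation}
\label{eq_H}
H=(D-A)^2+V\quad\text{on}\quad \R^2
\end{equation}
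be the magnetic Schr\"odinger operator. Here $D=i^{-1}\nabla$, the potentials $A\in W^{1,4}_{\mathrm{loc}}(\R^2;\R^2)$ and $V\in L^4_{\mathrm{loc}}(\R^2)$ are real, and $B=\p_1A_2-\p_2A_1$ is the magnetic field. We write $\Lambda_L=(-L/2,L/2)^d$, and for $f\ge 0$ on $\R^2$ we set
\[
\langle f\rangle=\limsup_{L\to\infty}L^{-2}\int_{\Lambda_L}f\,dx.
\]
Let $B_r(x)$ be the average of $B$ over the disc with center $x$ and radius $r$. We assume that for some $b\in\R$,
\begin{equation}
\label{eq_hyp}
\langle B^4\rangle+\langle V^4\rangle<\infty,\qquad \inf_{r>0}\,\langle |B_r-b|^2\rangle=0.
\end{equation}
These conditions hold almost surely for ergodic $B$ and $V$ with finite fourth moments, and then $b$ is the mean of $B$, see Appendix \ref{sec_app}.

Let $H_L$ be the Dirichlet realization of $H$ on $\Lambda_L$, and let $n_L^H(E,\eps)$ be the number of its eigenvalues in $[E-\eps,E+\eps]$. With $d$ the dimension of the space, we define
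\begin{equation}
\label{eq_def_m}
\nu_H(E,\eps)=\limsup_{L\to\infty}L^{-d}\,n_L^H(E,\eps),\qquad m_H(E)=\lim_{\eps\to 0}\nu_H(E,\eps).
\end{equation}
Whenever the integrated density of states (IDS) exists, $m_H(E)$ is its jump at $E$, that is, the degeneracy of the level $E$ per unit volume.

The IDS of an ergodic Schr\"odinger operator is known to be continuous in one dimension \cite{CS1} and on lattices \cite{CS2}, \cite{DS}. Its continuity in the multidimensional continuum is Problem 14 in Simon's list \cite{Simon}. Bourgain and Klein \cite{BK} proved it for $-\Delta+V$ with an arbitrary bounded $V$ when $d\le 3$. Their argument uses a quantitative unique continuation estimate with exponent $\beta=4/3$, and it requires $d<\beta/(\beta-1)$. With a magnetic field one cannot have $\beta<2$, as the Gaussian Landau states show, so the argument does not reach $d=2$.

Indeed, a constant field $b$ produces jumps of size $|b|/2\pi$ at the Landau levels. These levels are not always destroyed by perturbations. The lowest one persists for the Pauli operator with a variable field \cite{AC}, \cite{DN}. A generic periodic potential removes them when the flux is rational \cite{Klopp}, but some non-constant periodic potentials do not \cite{Danilov}.

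For periodic $A$ and $V$, so that $b=0$, continuity of the IDS follows from the absence of eigenvalues, proved in \cite{BS1} and \cite{Morame}. For random operators it has been deduced from Wegner estimates, see \cite{HLMW} and \cite{CHK} for constant fields, and \cite{HK}, \cite{Ueki}, \cite{EH} for random fields. These works need regularity of the probability distribution and a particular structure of the model. To our knowledge, continuity has remained open for a general ergodic field of mean zero, even a smooth bounded one, and no sharp bound for the jumps has been known when $b\neq 0$.

We settle both questions here. The mean flux turns out to be the only obstruction.

\begin{thm}
\label{thm_main}
Let $B$ and $V$ satisfy \eqref{eq_hyp}. Then the operator \eqref{eq_H} satisfies
\[
m_H(E)\le \frac{|b|}{2\pi}\quad\text{for all}\quad E\in\R.
\]
Equality holds at $E=0$ when $V=-\operatorname{sgn}(b)B$. In particular, the IDS is continuous for every such $V$ if and only if $b=0$.
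\end{thm}

\begin{rem}
The theorem is deterministic. It applies equally to periodic and almost periodic coefficients with any flux, and to Bernoulli, Poisson and Gaussian models.
\end{rem}

Our second result concerns Dirac operators. Let $\Pi=D-A$ and $\Pi_\pm=\Pi_1\pm i\Pi_2$. On $L^2(\R^2;\C^N\oplus\C^N)$ we consider
\begin{equation}
\label{eq_Dirac}
H=\cD+Q,\qquad \cD=\begin{pmatrix}0&\Pi_-+\cA^*\\ \Pi_++\cA&0\end{pmatrix},\qquad Q=\begin{pmatrix}Q_1&0\\0&Q_2\end{pmatrix},
\end{equation}
where $\cA$, $Q_1$, $Q_2$ are $N\times N$ matrix functions, and $Q$ is Hermitian. We write $\cD_0$ for $\cD$ when $N=1$ and $\cA=0$. For a Dirac operator, $n_L^H(E,\eps)$ denotes the largest dimension of a subspace of $H^1_0(\Lambda_L;\C^{2N})$ on which $\|(H-E)u\|\le\eps\|u\|$. The quantity $m_H(E)$ in \eqref{eq_def_m} is then again the jump of the IDS, see Lemma \ref{lem_app}.

\begin{thm}
\label{thm_Dirac}
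Let $B$, $\cA$ and $Q$ be bounded. Then the operator \eqref{eq_Dirac} satisfies
\[
m_H(E)\le m_{\cD}(0)\quad\text{for all}\quad E\in\R.
\]
If $N=1$, $\cA=0$, and $B$ satisfies \eqref{eq_hyp}, then $m_{\cD}(0)=|b|/2\pi$.
\end{thm}

For periodic coefficients, $N=1$ and $b=0$, the absence of jumps is contained in \cite{BS2}. An example with $N=2$ is the Bistritzer--MacDonald Hamiltonian of twisted bilayer graphene \cite{BM}. As written in \cite{BZ}, it has the form \eqref{eq_Dirac} with $A=0$, $\cA=\alpha\cA_0$, and $Q=\lambda Q_0$. Here $\cA_0$ and $Q_0$ are smooth and periodic, and $\alpha,\lambda\in\R$ are the tunnelling strengths. The value $\alpha$ is called magic if zero is an eigenvalue of the chiral model, $\lambda=0$. The magic values form a discrete set \cite{BEWZ}.

\begin{cor}
\label{cor_TBG}
If $\alpha$ is not magic, then the Bistritzer--MacDonald Hamiltonian has purely absolutely continuous spectrum for every $\lambda\in\R$.
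\end{cor}

In three dimensions, a field of constant direction produces no jumps at all.

\begin{thm}
\label{thm_3d}
Write $x=(x_1,x')\in\R\times\R^2$. Let $A\in L^\infty_{\mathrm{loc}}(\R^2;\R^2)$, let $g(x')$ be a measurable real symmetric matrix with $\kappa\le g\le\kappa^{-1}$, $\kappa>0$, and let $V\in L^\infty(\R^3)$ be real. Then the operator
\begin{equation}
\label{eq_H3}
H=D_{1}^2+(D_{x'}-A(x'))\cdot g(x')(D_{x'}-A(x'))+V(x)
\end{equation}
satisfies $\nu_H(E,\eps)\le C(\log(1/\eps))^{-1/8}$ for $0<\eps\le 1/2$. The constant $C$ depends only on $\kappa$ and on an upper bound for $\|V-E\|_{L^\infty}$.
\end{thm}

When $A=0$ and $g=I$, this is the three-dimensional estimate of \cite{BK}. We do not treat variable metrics in the plane or fields of variable direction in $\R^3$. Nor do we decide whether the flat bands at a magic $\alpha$ survive when $\lambda\ne 0$.

The method comes from the work of Krupchyk and Uhlmann \cite{KU} on periodic operators in transversal geometry. Following Thomas \cite{Thomas}, they replace $D_1$ by $D_1+\frac12+i\tau$ on a torus. Their $L^2$ estimate then comes from the imaginary part of the conjugated operator alone, whichever self-adjoint operator acts in the remaining variables. Without periodicity there is no quasimomentum, and no such lower bound holds on all functions. We keep the conjugation and count the dimensions on which the lower bound fails.

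We now describe the steps. The linear weight $\tau x_1$ is replaced by a bounded weight $\phi(x_1)$ whose slope alternates between $\tau$ and $-\tau$ on long intervals. If $\eps$ is small enough, multiplication by $e^\phi$ turns the spectral subspace for $[E-\eps,E+\eps]$ into a space of approximate solutions of the conjugated equation, of the same dimension. The corners of $\phi$ cost a small number of dimensions per unit volume. Discarding dimensions along a sparse family of walls is also the mechanism of \cite{DS} and \cite{BK} in the discrete case.

In the plane we combine this with the factorization of the Pauli operator, as was done for periodic operators in \cite{BS1}. Conjugation by $e^{\tau x_1}$ acts on the two factors as two opposite gauge transformations,
\begin{equation}
\label{eq_gauge}
\Pi_++i\tau=e^{-i\tau x_2}\,\Pi_+\,e^{i\tau x_2},\qquad \Pi_-+i\tau=e^{i\tau x_2}\,\Pi_-\,e^{-i\tau x_2}.
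\end{equation}
This lets us turn approximate eigenfunctions of $H$, at any energy, into approximate zero modes of $\cD_0$, without losing dimensions. We arrive at
\[
m_H(E)\le m_{\cD_0}(0).
\]
The right hand side is computed by an Aharonov--Casher argument \cite{AC}, localized to large discs in the spirit of the holomorphic Morse inequalities \cite{Demailly}, \cite{Berman}. For Dirac operators the potential $Q$ is not small relative to $\tau$, and we remove it by averaging over $\tau$, an idea familiar from \cite{HT}.

Section \ref{sec_weight} introduces the weight. Section \ref{sec_3d} gives the proof of Theorem \ref{thm_3d}, which is the simplest and the closest to \cite{KU}. Theorem \ref{thm_main} is proved in Section \ref{sec_plane}, and Theorem \ref{thm_Dirac} and its corollary in Section \ref{sec_Dirac}. Appendix \ref{sec_app} relates \eqref{eq_hyp} and \eqref{eq_def_m} to the usual ergodic setting.

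\section{Conjugating by a bounded weight}
\label{sec_weight}

In this section $H$ is any of the operators \eqref{eq_H}, \eqref{eq_Dirac}, \eqref{eq_H3}, under the assumptions of the corresponding theorem. When $d=3$ we set $\Pi=(D_1,D_{x'}-A)$. The energy $E$ is fixed. Constants $c,C>0$ may depend on $E$ and on the bounds for the coefficients, but not on the parameters $T$, $\tau$, $\eps$, $L$ below. Estimates are meant for large $T$, and for $L$ large depending on $T$ and on the coefficients. Functions in $H^1_0(\Lambda_L)$ are extended by zero.

We use the magnetic Lieb--Thirring inequality, see \cite[Chapter 4]{LS}. If $f_1,\dots,f_n\in H^1_0(\Lambda_L;\C^N)$ are orthonormal in $L^2$ and $\rho=\sum_j|f_j|^2$, then
\begin{equation}
\label{eq_LT}
L^{-2}n^{1+2/d}\le\int\rho^{1+2/d}\,dx\le C_{d,N}\sum_{j}\|\Pi f_j\|^2,
\end{equation}
with a constant independent of $A$. The first inequality here is H\"older's. In particular,
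\begin{equation}
\label{eq_Weyl}
\|\Pi f\|^2\le\mu\|f\|^2\ \text{ on }\ \mathcal F\subset H^1_0(\Lambda_L;\C^N)\quad\Longrightarrow\quad \dim\mathcal F\le C\mu^{d/2}L^d.
\end{equation}
We also use Markov's inequality in the following form: a non-negative quadratic form with trace at most $t$ on a finite-dimensional Hilbert space is bounded by $s\|v\|^2$ on a subspace of codimension at most $t/s$.

Let
\begin{equation}
\label{eq_param}
\ell=T^7,\qquad 0\le\tau\le 2T,\qquad 0<\eps\le e^{-3T^8},
\end{equation}
and set
\[
\phi(x)=\tau\dist(x_1,2\ell\Z).
\]
Then $0\le\phi\le 2T^8$ and $\p_1\phi=\sigma\tau$, where $\sigma=\pm1$ is constant between consecutive points of $\ell\Z$.

Choose $\chi_1\in C_0^\infty((-L/2,L/2)\setminus\ell\Z)$ with $0\le\chi_1\le1$ and $|\chi_1^{(k)}|\le CT^{-k}$ for $k=1,2$, such that $\chi_1=1$ at the points of the interval whose distance to $\ell\Z\cup\{\pm L/2\}$ is at least $T$. We put $\chi(x)=\chi_1(x_1)\chi_1(x_2)$ if $d=2$, and $\chi(x)=\chi_1(x_1)$ if $d=3$. Thus $\sigma$ is locally constant near $\supp\chi$.

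For a Schr\"odinger operator, let $\cU$ be the spectral subspace of $H_L$ for $[E-\eps,E+\eps]$. For a Dirac operator, let $\cU$ be a subspace realizing $n_L^H(E,\eps)$. The space
\[
\cK=e^{\phi}\,\cU\subset H^1_0(\Lambda_L)
\]
has dimension $n=n_L^H(E,\eps)$. For $v=e^\phi u\in\cK$ we write $h=e^\phi(H-E)u\in L^2(\Lambda_L)$. By \eqref{eq_param},
\begin{equation}
\label{eq_h}
\|h\|\le e^{2T^8}\eps\|u\|\le T^{-1}\|v\|.
\end{equation}

\begin{lem}
\label{lem_apriori}
Let $v_1,\dots,v_n$ be an orthonormal basis of $\cK$, and let $\rho=\sum_j|v_j|^2$. Then $n\le CL^d$, and
\begin{equation}
\label{eq_kinetic}
\sum_j\|\Pi v_j\|^2+\int\rho^{1+2/d}\,dx\le CT^2L^d,
\end{equation}
\begin{equation}
\label{eq_walls}
\sum_j\|(1-\chi)v_j\|^2\le CT^{-1}L^d.
\end{equation}
\end{lem}

\begin{proof}
In the Schr\"odinger case, let $q_0$ be the quadratic form of $H_L$ with $V=0$. Pairing $(H_L-E)u$ with $e^{2\phi}u\in H^1_0(\Lambda_L)$, we get
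\[
\operatorname{Re}\,(h,v)=q_0[v]-\tau^2\|v\|^2+\int(V-E)|v|^2\,dx.
\]
Hence
\begin{equation}
\label{eq_Agmon}
c\|\Pi v\|^2\le(\tau^2+1)\|v\|^2+\int|V-E|\,|v|^2\,dx,\qquad v\in\cK.
\end{equation}
In the Dirac case, we have $[\Pi_1,\Pi_2]=iB$, and therefore
\begin{equation}
\label{eq_Pauli}
\|\Pi_\pm f\|^2=\|\Pi f\|^2\mp\int B|f|^2\,dx
\end{equation}
for compactly supported $f\in H^1$. Since $B$ and $\cA$ are bounded, it follows that
\begin{equation}
\label{eq_elliptic}
\|\Pi f\|\le C(\|\cD f\|+\|f\|).
\end{equation}
Also $\|\cD v\|\le\|h\|+(\tau+C)\|v\|$. Thus \eqref{eq_Agmon} holds in this case too, without the last term.

We sum \eqref{eq_Agmon} over the basis and use \eqref{eq_LT}, together with
\[
\int|V-E|\rho\,dx\le\eta\int\rho^{1+2/d}\,dx+C_\eta\int_{\Lambda_L}|V-E|^{1+d/2}\,dx
\]
for a small $\eta>0$. This gives
\[
\sum_j\|\Pi v_j\|^2+\int\rho^{1+2/d}\,dx\le C(\tau^2+1)n+CL^d.
\]
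The number $n$ does not depend on $\tau$. Taking $\tau=0$ and using the first inequality in \eqref{eq_LT}, we find that $n\le CL^d$, and \eqref{eq_kinetic} follows.

Finally, the set $S=\{x\in\Lambda_L:\chi(x)\neq1\}$ has measure at most $CT^{-6}L^d$. By H\"older's inequality and \eqref{eq_kinetic},
\[
\int_S\rho\,dx\le C\,T^{-\frac{12}{d+2}}\,T^{\frac{2d}{d+2}}L^d\le CT^{-1}L^d,\qquad d=2,3,
\]
which implies \eqref{eq_walls}.
\end{proof}

\section{Proof of Theorem \ref{thm_3d}: the case of transversal geometry}
\label{sec_3d}

Let $H_\perp$ be the Dirichlet realization of $(D_{x'}-A)\cdot g(D_{x'}-A)$ on the square $(-L/2,L/2)^2$, and let $\mu_k$ be its eigenvalues. Let $T\le\tau\le 2T$, and set
\[
H_\tau=(D_1+i\sigma\tau)^2+H_\perp.
\]
As $V$ is bounded, every $u\in\cU$ has $D_1^2u\in L^2$ and $H_\perp u\in L^2$. For $v\in\cK$ and $w=\chi v$, we have
\[
H_\tau w=\chi\big(h-(V-E)v\big)-2i\chi_1'(D_1+i\sigma\tau)v-\chi_1''v.
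\]
By \eqref{eq_Agmon}, $\|D_1v\|\le CT\|v\|$, and so $\|H_\tau w\|\le C\|v\|$. By \eqref{eq_walls} and Markov's inequality, $\|w\|\ge\|v\|/2$ on a subspace of $\cK$ of codimension at most $CT^{-1}L^3$. We have thus found a space of functions $w$, of dimension at least $n-CT^{-1}L^3$, on which
\begin{equation}
\label{eq_3d_small}
\|H_\tau w\|\le M\|w\|.
\end{equation}
Here $M\ge1$ is independent of $T$, $\tau$ and $L$.

The functions $w$ vanish near the planes $x_1\in\ell\Z$. On each of the at most $L/\ell+2$ slabs between these planes that meet $\Lambda_L$, we may therefore regard them as antiperiodic in $x_1$. With this boundary condition, $H_\tau$ is a normal operator on each slab, with the eigenvalues
\[
\xi_j^2+2i\sigma\tau\xi_j-\tau^2+\mu_k,\qquad \xi_j=\frac{2\pi}{\ell}\Big(j+\frac12\Big),\quad j\in\Z.
\]
The dimension of a space satisfying \eqref{eq_3d_small} is at most the total number of these eigenvalues of modulus $\le M$.

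For such an eigenvalue the imaginary part gives $2\tau|\xi_j|\le M$. For every $s>0$ there are at most $4s$ integers with $|j+\frac12|\le s$, so at most $M\ell/T$ values of $j$ occur. If $T^2\ge 2M$, the real part then gives
\begin{equation}
\label{eq_window}
|\mu_k-\tau^2|\le 2M.
\end{equation}
By \eqref{eq_Weyl} in two dimensions, at most $CT^2L^2$ of the $\mu_k$ lie below $5T^2$. Averaging over $\tau^2\in[T^2,4T^2]$, we can choose $\tau$ so that \eqref{eq_window} holds for at most $CML^2$ values of $k$. With this choice,
\[
n\le CT^{-1}L^3+\Big(\frac L\ell+2\Big)\frac{M\ell}{T}\,CML^2\le CT^{-1}L^3.
\]
Taking $T=(\frac13\log(1/\eps))^{1/8}$ proves Theorem \ref{thm_3d} for small $\eps$. For the remaining values of $\eps$ it follows from \eqref{eq_Weyl}.

\section{Proof of Theorem \ref{thm_main}: the Schr\"odinger operator in the plane}
\label{sec_plane}

\subsection{Comparison with the Dirac operator}

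\begin{prop}
\label{prop_comparison}
Let $H$ be the operator \eqref{eq_H}, and assume \eqref{eq_hyp}. For large $T$ and $0<\eps\le e^{-3T^8}$,
\[
\nu_H(E,\eps)\le\nu_{\cD_0}(0,3T^{-1/4})+CT^{-1/2}.
\]
\end{prop}

\begin{proof}
Take $\tau=T$ in Section \ref{sec_weight}. Let $v\in\cK$ and $w=\chi v$. By interior elliptic regularity, $w$ belongs to $H^2$, and it has compact support in $\Lambda_L$. Near $\supp\chi$ we define
\[
H_\tau=(\Pi_1+i\sigma\tau)^2+\Pi_2^2,\qquad X=\Pi_++i\sigma\tau,\qquad Y=\Pi_-+i\sigma\tau.
\]
Since $[\Pi_1,\Pi_2]=iB$, we have
\begin{equation}
\label{eq_factor}
XY=H_\tau+B,\qquad YX=H_\tau-B.
\end{equation}
Moreover, with $e_1=(1,0)$,
\[
H_\tau w=\chi\big(h-(V-E)v\big)-2i\nabla\chi\cdot(\Pi+i\sigma\tau e_1)v-(\Delta\chi)v.
\]
Let $w_j=\chi v_j$, with $v_j$ and $\rho$ as in Lemma \ref{lem_apriori}. That lemma gives $\|\rho\|_{L^2}\le CTL$. Using \eqref{eq_h} and \eqref{eq_hyp}, we obtain
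\begin{equation}
\label{eq_trace}
\begin{aligned}
\sum_j\|(H_\tau\pm B)w_j\|^2&\le Cn+CT^{-2}\sum_j\|\Pi v_j\|^2+C\int\big((V-E)^2+B^2\big)\rho\,dx\\
&\le CL^2+CL\|\rho\|_{L^2}\le CTL^2.
\end{aligned}
\end{equation}

To each $v\in\cK$ we associate the spinor
\[
Fv=(f_+,f_-)=\frac1{2\tau}\big(e^{i\sigma\tau x_2}\,Yw,\ e^{-i\sigma\tau x_2}\,Xw\big)\in H^1_0(\Lambda_L;\C^2).
\]
By \eqref{eq_gauge} and \eqref{eq_factor},
\[
\Pi_+f_+=\frac{1}{2\tau}e^{i\sigma\tau x_2}(H_\tau+B)w,\qquad \Pi_-f_-=\frac{1}{2\tau}e^{-i\sigma\tau x_2}(H_\tau-B)w.
\]
Therefore \eqref{eq_trace} yields
\begin{equation}
\label{eq_DF}
\sum_j\|\cD_0Fv_j\|^2\le CT^{-1}L^2.
\end{equation}
On the other hand, the parallelogram identity and the symmetry of $\Pi_1$ give
\[
\|Xw\|^2+\|Yw\|^2=2\|(\Pi_1+i\sigma\tau)w\|^2+2\|\Pi_2w\|^2\ge2\tau^2\|w\|^2,
\]
so that
\begin{equation}
\label{eq_F_lower}
\|Fv\|^2\ge\tfrac12\|\chi v\|^2.
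\end{equation}

By \eqref{eq_walls}, \eqref{eq_DF} and Markov's inequality, there is a subspace of $\cK$ of codimension at most $CT^{-1/2}L^2$ on which
\[
\|(1-\chi)v\|^2+\|\cD_0Fv\|^2\le T^{-1/2}\|v\|^2.
\]
On this subspace $\|\chi v\|\ge\|v\|/2$. Hence $\|Fv\|\ge\|v\|/3$ by \eqref{eq_F_lower}. Thus $F$ is injective there, and $\|\cD_0Fv\|\le3T^{-1/4}\|Fv\|$. We conclude that
\[
n_L^H(E,\eps)\le n_L^{\cD_0}(0,3T^{-1/4})+CT^{-1/2}L^2,
\]
and it remains to divide by $L^2$ and let $L\to\infty$.
\end{proof}

\subsection{Counting the zero modes}

Let $n_L^\pm(\delta)$ be the largest dimension of a subspace of $H^1_0(\Lambda_L)$ on which $\|\Pi_\pm f\|\le\delta\|f\|$. By \eqref{eq_Pauli} and the min--max principle, this is the number of Dirichlet eigenvalues of $(D-A)^2\mp B$ in $[0,\delta^2]$, and
\begin{equation}
\label{eq_split}
n_L^{\cD_0}(0,\delta)=n_L^+(\delta)+n_L^-(\delta).
\end{equation}
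We write $b_\pm=\max(\pm b,0)$. The next result is a version of the Aharonov--Casher theorem for fields having a mean value.

\begin{prop}
\label{prop_AC}
If $B$ satisfies \eqref{eq_hyp}, then
\[
\lim_{\delta\to0}\,\limsup_{L\to\infty}L^{-2}n_L^\pm(\delta)=\frac{b_\pm}{2\pi}.
\]
\end{prop}

Complex conjugation exchanges the two signs and replaces $B$ by $-B$, so it is enough to treat $n_L^+$. We need two lemmas.

Let $\Omega=\Omega(x,R)$ be the disc with center $x$ and radius $R$, and let $\psi_\Omega\in W^{2,4}(\Omega)$ solve
\[
\Delta\psi_\Omega=B-b\ \text{ in }\Omega,\qquad \psi_\Omega=0\ \text{ on }\p\Omega.
\]
Fix $0<\gamma<1/4$. We call $\Omega$ \emph{good} if $\|\psi_\Omega\|_{L^\infty}\le\gamma^2R^2$. Let $Z_R$ be the set of centers of the discs of radius $R$ that are not good.

\begin{lem}
\label{lem_good}
For each fixed $\gamma$, we have $\langle 1_{Z_R}\rangle\to0$ as $R\to\infty$.
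\end{lem}

\begin{proof}
For $y\in\Omega$, let $G$ be the Green function of $\Omega$ with pole at $y$, extended by zero. Then $\|G\|_{L^2}\le CR$ and $\|\nabla G\|_{L^{4/3}}\le CR^{1/2}$, uniformly in $y$. Let $r\le R$, and let $G_r$ denote the average of $G$ over discs of radius $r$. We have
\[
|\psi_\Omega(y)|\le\Big|\int(G-G_r)B\Big|+\Big|\int G\,(B_r-b)\Big|,
\]
and $\|G-G_r\|_{L^{4/3}}\le r\|\nabla G\|_{L^{4/3}}$. Hence $s_R(x)=R^{-2}\|\psi_{\Omega(x,R)}\|_{L^\infty}$ satisfies
\[
s_R(x)\le C\frac rR\Big(R^{-2}\int_{\Omega(x,2R)}B^4\Big)^{1/4}+C\Big(R^{-2}\int_{\Omega(x,R)}|B_r-b|^2\Big)^{1/2}.
\]
Averaging over $x$, we get
\[
\langle s_R^2\rangle\le C(r/R)^2\langle B^4\rangle^{1/2}+C\langle|B_r-b|^2\rangle.
\]
By \eqref{eq_hyp}, $\langle s_R^2\rangle\to0$ as $R\to\infty$. Finally, $\langle 1_{Z_R}\rangle\le\gamma^{-4}\langle s_R^2\rangle$.
\end{proof}

\begin{lem}
\label{lem_disc}
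Let $\Omega$ be a good disc of radius $R$, and let $\Omega'$ be the concentric disc of radius $R'=(1-\gamma)R$.

\emph{(i)} There is a subspace of $H^1(\Omega)$, of codimension at most
\[
M_R=(b_+/2+3\gamma)R^2+1,
\]
on which
\[
\|f\|_{L^2(\Omega')}\le e^{-\gamma^2R^2}\|f\|_{L^2(\Omega)}+C_R\|\Pi_+f\|_{L^2(\Omega)}.
\]
Here $C_R$ depends only on $R$ and $b$.

\emph{(ii)} If $b>0$, there is a subspace of $H^1_0(\Omega)$, of dimension at least
\[
\big(b(1-\gamma)^4/2-3\gamma\big)R^2-1,
\]
on which $\|\Pi_+f\|\le C(\gamma R)^{-1}e^{-\gamma^2R^2}\|f\|$.
\end{lem}

\begin{proof}
Let $z$ be the complex coordinate centered at the center of $\Omega$, and let $\psi=b|z|^2/4+\psi_\Omega$. Since $\Delta\psi=B$, we have $A=(-\p_2\psi,\p_1\psi)+\nabla\vartheta$ on $\Omega$, with a real $\vartheta\in W^{2,4}(\Omega)$. Consequently,
\[
\Pi_+=-2i\,e^{i\vartheta-\psi}\,\p_{\bar z}\,e^{\psi-i\vartheta}.
\]
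As $\Omega$ is good, on every subset of $\Omega$ the $L^2$ norm of $e^{i\vartheta-\psi}p$ differs from that of $e^{-b|z|^2/4}p$ by a factor of at most $e^{\gamma^2R^2}$. For the latter norm, the monomials $z^j$ are orthogonal on all centered discs and annuli. We set $\omega_j(r)=r^{2j+1}e^{-br^2/2}$.

(i) The substitution $r\mapsto(1-\gamma)r$ gives
\[
\int_0^{R'}\omega_j\,dr=(1-\gamma)^{2j+2}\int_0^R\omega_j\,e^{b(2\gamma-\gamma^2)r^2/2}\,dr\le e^{-2\gamma j+\gamma b_+R^2}\int_0^R\omega_j\,dr.
\]
The last exponential is at most $e^{-6\gamma^2R^2}$ when $j\ge(b_+/2+3\gamma)R^2$. Hence, if $p\in L^2(\Omega)$ is holomorphic and its Taylor coefficients with smaller indices vanish, then $f_0=e^{i\vartheta-\psi}p$ satisfies
\begin{equation}
\label{eq_f0}
\|f_0\|_{L^2(\Omega')}\le e^{-\gamma^2R^2}\|f_0\|_{L^2(\Omega)}.
\end{equation}

Given $f\in H^1(\Omega)$, let $p$ be $e^{\psi-i\vartheta}f$ minus the Cauchy transform over $\Omega$ of $\p_{\bar z}(e^{\psi-i\vartheta}f)$. Then $p$ is holomorphic and depends linearly on $f$. The Cauchy transform has norm at most $CR$ on $L^2(\Omega)$, and $|\psi|\le(|b|+1)R^2$. Therefore
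\[
2\|f-f_0\|_{L^2(\Omega)}\le C_R\|\Pi_+f\|_{L^2(\Omega)}.
\]
The vanishing of the Taylor coefficients imposes at most $M_R$ linear conditions on $f$, and under these conditions (i) follows from \eqref{eq_f0}.

(ii) The same substitution gives
\[
\int_0^{R'}\omega_j\,dr\ge\int_{(1-\gamma)R'}^{R'}\omega_j\,dr\ge\exp\Big(-\frac{(2j+2)\gamma}{1-\gamma}+b\gamma(1-\gamma)^3R^2\Big)\int_{R'}^R\omega_j\,dr.
\]
The exponential is at least $e^{6\gamma^2R^2}$ when $j+1\le(b(1-\gamma)^4/2-3\gamma)R^2$. If $p$ is a linear combination of the corresponding monomials, then $f_0=e^{i\vartheta-\psi}p$ satisfies $\Pi_+f_0=0$ and
\[
\|f_0\|_{L^2(\Omega\setminus\Omega')}\le e^{-\gamma^2R^2}\|f_0\|_{L^2(\Omega')}.
\]
We take $f=\zeta f_0$, where $\zeta\in C_0^\infty(\Omega)$ equals $1$ on $\Omega'$ and $|\nabla\zeta|\le C(\gamma R)^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_AC}]
We begin with the upper bound. Let $\delta\le1$, and let $f_1,\dots,f_n$ be an orthonormal basis of a space $\mathcal F$ realizing $n=n_L^+(\delta)$. The functions
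\[
\rho=\sum_j|f_j|^2,\qquad \rho_+=\sum_j|\Pi_+f_j|^2
\]
do not depend on the choice of the basis, and $\int\rho_+\le\delta^2n$. By \eqref{eq_LT} and \eqref{eq_Pauli},
\[
\|\rho\|_{L^2}^2\le C\big(n+\|B\|_{L^2(\Lambda_L)}\|\rho\|_{L^2}\big)\le CL\|\rho\|_{L^2}.
\]
Thus $\|\rho\|_{L^2}\le CL$ and $n\le CL^2$.

If $x\notin Z_R$, we can choose the basis so that all but at most $M_R$ of its elements restrict to the subspace in Lemma \ref{lem_disc}(i). This gives
\[
\int_{\Omega(x,R')}\rho\le M_R+2e^{-2\gamma^2R^2}\int_{\Omega(x,R)}\rho+2C_R^2\int_{\Omega(x,R)}\rho_+.
\]
We integrate this over $x\in\Lambda_{L+2R}\setminus Z_R$. For the remaining centers, the Cauchy--Schwarz inequality gives
\[
\int_{Z_R\cap\Lambda_{L+2R}}\int_{\Omega(x,R')}\rho\,dy\,dx\le\pi R'^2\,\|\rho\|_{L^2}\,|Z_R\cap\Lambda_{L+2R}|^{1/2}.
\]
The integral of $\int_{\Omega(x,R')}\rho$ over all $x\in\Lambda_{L+2R}$ equals $\pi R'^2n$. It follows that
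\[
\limsup_{L\to\infty}L^{-2}n_L^+(\delta)\le\frac{M_R}{\pi(1-\gamma)^2R^2}+Ce^{-2\gamma^2R^2}+CC_R^2\delta^2+C\langle1_{Z_R}\rangle^{1/2}.
\]
Letting first $\delta\to0$, then $R\to\infty$, and finally $\gamma\to0$, we obtain the upper bound $b_+/2\pi$ by Lemma \ref{lem_good}.

For the lower bound we may assume that $b>0$. Fix $\delta>0$ and a small $\gamma$. By Vitali's theorem there are finitely many disjoint discs in the unit square, of radii $r_i$, with total area at least $1-\gamma$. We repeat this configuration periodically, dilate it by $R$, and translate it by $a\in[0,R]^2$. Consider the discs of the resulting family that have centers in $\Lambda_L$ and are not good. Their total area, averaged over $a$, equals
\[
\sum_i\pi r_i^2\,|Z_{Rr_i}\cap\Lambda_L|.
\]
By Lemma \ref{lem_good}, this is at most $\gamma L^2$ if $R$, and then $L$, are large. Hence for some $a$ the good discs contained in $\Lambda_L$ cover an area of at least $(1-3\gamma)L^2$.

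For large $R$, each of the spaces given by Lemma \ref{lem_disc}(ii) on these discs satisfies $\|\Pi_+f\|\le\delta\|f\|$. So does their direct sum, since the discs are disjoint. Therefore
\[
\liminf_{L\to\infty}L^{-2}n_L^+(\delta)\ge\frac{1-3\gamma}{\pi}\Big(\frac{b(1-\gamma)^4}{2}-4\gamma\Big),
\]
and we let $\gamma\to0$.
\end{proof}

Theorem \ref{thm_main} now follows. By \eqref{eq_split} and Proposition \ref{prop_AC},
\begin{equation}
\label{eq_mD}
m_{\cD_0}(0)=\frac{|b|}{2\pi}.
\end{equation}
Letting $T\to\infty$ in Proposition \ref{prop_comparison}, we get $m_H(E)\le|b|/2\pi$. If $\pm b>0$ and $V=\mp B$, then $n_L^H(0,\eps)=n_L^\pm(\eps^{1/2})$, and Proposition \ref{prop_AC} shows that $m_H(0)=|b|/2\pi$.

\section{Proof of Theorem \ref{thm_Dirac}: the Dirac operator}
\label{sec_Dirac}

Let $H_0=(D-A)^2$ on $L^2(\R^2)$. The operator $\cD$ is essentially self-adjoint on $C_0^\infty$. By \eqref{eq_Pauli} and \eqref{eq_elliptic}, its domain is the form domain of $H_0$, and the operators $(H_0+1)^{1/2}(\cD\pm i)^{-1}$ are bounded. In the notation of Section \ref{sec_weight}, we define
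\[
U=\diag\big(e^{i\sigma\tau x_2},e^{-i\sigma\tau x_2}\big),\qquad Q_\tau=1_{\Lambda_L}U^{-2}(Q-E),
\]
and
\[
K_\tau=(\cD+i)^{-1}Q_\tau(\cD+i)^{-1}.
\]

\begin{lem}
\label{lem_average}
There is $\tau\in[0,T]$ such that $\|K_\tau\|_{\mathrm{HS}}^2\le CT^{-1}L^2$.
\end{lem}

\begin{proof}
Let $\cR_0=(H_0+1)^{-1}$. Then $\|K_\tau\|_{\mathrm{HS}}\le C\|\cR_0^{1/2}Q_\tau\cR_0^{1/2}\|_{\mathrm{HS}}$. Each entry of $Q_\tau$ is a sum of two terms $q(x)e^{\pm2i\tau x_2}$, where $q$ is bounded, supported in $\Lambda_L$, and independent of $\tau$. For such a term,
\[
\|\cR_0^{1/2}qe^{\pm2i\tau x_2}\cR_0^{1/2}\|_{\mathrm{HS}}^2=\iint q(x)\overline{q(y)}\,e^{\pm2i\tau(x_2-y_2)}|\cR_0(x,y)|^2\,dx\,dy.
\]
By the diamagnetic inequality, $|\cR_0(x,y)|\le G_0(x-y)$, where $G_0$ is the convolution kernel of $(-\Delta+1)^{-1}$. This kernel has a logarithmic singularity and decays exponentially, so $\int G_0(x_1,x_2)^2\,dx_1$ is bounded uniformly in $x_2$. Integrating the last identity against $e^{-\tau^2/T^2}d\tau$ over $\R$, we obtain at most
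\[
CL^2\,T\int_{\R^2}G_0(x)^2e^{-T^2x_2^2}\,dx\le CL^2.
\]
Hence $\int_0^T\|K_\tau\|_{\mathrm{HS}}^2\,d\tau\le CL^2$, and the lemma follows.
\end{proof}

Fix $\tau$ as in Lemma \ref{lem_average}. By \eqref{eq_gauge}, near $\supp\chi$ we have
\[
e^{\phi}\cD e^{-\phi}=U\cD U.
\]
For $v\in\cK$, the function $w=U\chi v$ therefore satisfies
\begin{equation}
\label{eq_Dw}
\cD w+Q_\tau w=r,\qquad r=U^{-1}\big(\chi h+[\cD,\chi]v\big),\qquad\|r\|\le CT^{-1}\|v\|.
\end{equation}
In particular, $\|(\cD+i)w\|\le C\|v\|$. We introduce the corrector
\[
k=(\cD+i)^{-1}Q_\tau w=K_\tau(\cD+i)w,
\]
which depends linearly on $v$. By Lemma \ref{lem_average} and \eqref{eq_walls}, the quadratic form
\[
v\mapsto\|(1-\chi)v\|^2+\|k\|^2
\]
has trace at most $CT^{-1}L^2$ on $\cK$. It is therefore bounded by $T^{-1/2}\|v\|^2$ on a subspace $\cK'$ of codimension at most $CT^{-1/2}L^2$.

Let $\zeta\in C_0^\infty(\Lambda_{L+2})$ be equal to $1$ on $\Lambda_L$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le C$. We set
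\[
f=w+\zeta k\in H^1_0(\Lambda_{L+2};\C^{2N}).
\]
Since $\cD k=Q_\tau w-ik$ and $\zeta Q_\tau=Q_\tau$, equation \eqref{eq_Dw} gives
\[
\cD f=r-i\zeta k+[\cD,\zeta]k.
\]
For $v\in\cK'$ we thus have $\|f\|\ge(1-2T^{-1/4})\|v\|$ and $\|\cD f\|\le CT^{-1/4}\|v\|$. Consequently,
\[
n_L^H(E,\eps)\le n_{L+2}^{\cD}(0,CT^{-1/4})+CT^{-1/2}L^2,
\]
and hence
\begin{equation}
\label{eq_Dirac_comparison}
\nu_H(E,\eps)\le\nu_{\cD}(0,CT^{-1/4})+CT^{-1/2},\qquad0<\eps\le e^{-3T^8}.
\end{equation}
Letting $T\to\infty$, we get $m_H(E)\le m_\cD(0)$. The last assertion of Theorem \ref{thm_Dirac} is \eqref{eq_mD}.

\begin{rem}
If $B=0$ and $\cA=0$, then $\nu_\cD(0,\delta)\le C\delta^2$ by \eqref{eq_Weyl}. In this case \eqref{eq_Dirac_comparison} gives $\nu_H(E,\eps)\le C(\log(1/\eps))^{-1/16}$ for small $\eps$. Thus the IDS of the planar Dirac operator with a bounded mass and a bounded electric potential is log-H\"older continuous.
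\end{rem}

\begin{proof}[Proof of Corollary \ref{cor_TBG}]
For a periodic Dirac operator, $m_H(E)=0$ if and only if $E$ is not an eigenvalue, see the end of Appendix \ref{sec_app}. If $\alpha$ is not magic, then $m_\cD(0)=0$. By Theorem \ref{thm_Dirac}, $m_H(E)=0$ for all $E$, so $H$ has no eigenvalues. The Floquet fibers of $H$ depend analytically on the quasimomentum and have compact resolvents, and therefore the singular continuous spectrum is empty \cite{GN}.
\end{proof}

\begin{appendix}

\section{Ergodic coefficients and the density of states}
\label{sec_app}

The facts collected here are of a standard nature. They explain the meaning of \eqref{eq_hyp} and \eqref{eq_def_m}.

\subsection{Ergodic fields and Schr\"odinger operators}

Let $B$ and $V$ be stationary and ergodic under $\R^2$ or $\Z^2$, with $\mathbb E\int_{\Lambda_1}(B^4+V^4)\,dx<\infty$, and let $b=\mathbb E\int_{\Lambda_1}B\,dx$. By the pointwise ergodic theorem, almost surely $\langle B^4\rangle+\langle V^4\rangle<\infty$ and
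\[
\langle|B_r-b|^2\rangle=\mathbb E\int_{\Lambda_1}|B_r-b|^2\,dx,\qquad r=1,2,\dots.
\]
The right hand side tends to zero as $r\to\infty$ by the mean ergodic theorem. Hence \eqref{eq_hyp} holds almost surely. A potential $A\in W^{1,4}_{\mathrm{loc}}$ for $B$ is given by $(-\p_2\psi,\p_1\psi)$, where $\Delta\psi=B$, and $n_L^H$ does not depend on the gauge.

The density of states measure $\mu$ of a Schr\"odinger operator is the vague limit of the eigenvalue counting measures of $H_L$, divided by $L^d$. When it exists,
\[
\mu\big((E-\eps,E+\eps)\big)\le\nu_H(E,\eps)\le\mu\big([E-\eps,E+\eps]\big),
\]
so that $m_H(E)=\mu(\{E\})$.

\subsection{Dirac operators}

For the operator \eqref{eq_Dirac} with bounded $B$, $\cA$ and $Q$, the density of states is defined by the local traces
\[
t_L(\eps)=\tr\big(1_{\Lambda_L}P\,1_{\Lambda_L}\big),\qquad P=1_{[E-\eps,E+\eps]}(H).
\]

\begin{lem}
\label{lem_app}
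We have $m_H(E)=\lim_{\eps\to0}\limsup_{L\to\infty}L^{-2}t_L(\eps)$.
\end{lem}

\begin{proof}
We may take $E=0$ and $\eps<1$. If $\|Hu\|\le\eps^{3/2}\|u\|$, then $\|Pu\|^2\ge(1-\eps)\|u\|^2$. Hence
\[
(1-\eps)\,n_L^H(0,\eps^{3/2})\le t_L(\eps).
\]

For the opposite inequality, let $L'=L+C/\eps$, and choose $\theta\in C_0^\infty(\Lambda_{L'})$ with $0\le\theta\le1$, $\theta=1$ on $\Lambda_L$, and $|\nabla\theta|\le\eps$. Let $\cR=(H+i)^{-1}$, and let $a$ be a bounded matrix function supported in $\Lambda_{L'+2}$. Suppose that $\|a\cR f\|\ge s\|f\|$ on a subspace. Cutting $\cR f$ off to $\Lambda_{L'+4}$ and applying \eqref{eq_elliptic} and \eqref{eq_Weyl}, we see that this subspace has dimension at most $Cs^{-2}L'^2$. Therefore the Schatten norm of $a\cR$ satisfies $\|a\cR\|_{S_3}^3\le CL'^2$.

If $\zeta\in C_0^\infty(\Lambda_{L'+2})$ equals $1$ on $\Lambda_{L'}$, then
\[
\theta\cR^2=\theta\cR\big(\zeta\cR+[H,\zeta]\cR^2\big).
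\]
Since $P=\cR^2(H+i)^2P$, H\"older's inequality for Schatten norms shows that the singular values $s_j\le1$ of $\theta P$ satisfy $\sum_js_j^{3/2}\le CL'^2$. Thus
\[
t_L(\eps)\le\sum_js_j^2\le\#\{j:s_j\ge\eps^{1/2}\}+C\eps^{1/4}L'^2.
\]
On the span of the singular vectors $u\in\operatorname{Ran}P$ with $s_j\ge\eps^{1/2}$, we have
\[
\|H(\theta u)\|\le2\eps\|u\|\le2\eps^{1/2}\|\theta u\|.
\]
So $t_L(\eps)\le n_{L'}^H(0,2\eps^{1/2})+C\eps^{1/4}L'^2$, and the lemma follows.
\end{proof}

If $H$ is periodic with a fundamental cell $\mathcal C$, Lemma \ref{lem_app} gives
\[
m_H(E)=|\mathcal C|^{-1}\tr\big(1_{\mathcal C}\,1_{\{E\}}(H)\,1_{\mathcal C}\big),
\]
which vanishes exactly when $E$ is not an eigenvalue. For ergodic coefficients and a fixed $E$, the same formula holds almost surely, with an expectation on the right hand side.

\end{appendix}

\end{document}
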